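\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dmax}{d_{\max}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\bd}{bd}

\title{A Constant-Factor Approximation for\\ Congestion Minimization in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{congestion minimization}, every demand of a multiflow instance must be routed integrally, and the goal is to exceed the capacities by as small a factor as possible. For planar supply graphs, constant-factor approximations have been known only under further restrictions on the graph or on the placement of the demands, such as those that guarantee an uncrossed flow.

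We give a polynomial time constant-factor approximation for all undirected planar graphs and arbitrary demands. In particular, given any planar edge-disjoint paths instance, we either certify that it is infeasible or route all of its pairs with constant congestion. The result extends to unsplittable flow under the no-bottleneck assumption.

The proof has two parts. First, we show that planar routing is local up to a constant factor: a fractional routing, together with an integral routing for each dual ball of radius $O((\log n)^{\epsilon})$, can be assembled into an integral routing of the whole graph. Second, we solve the problem on a ball of radius $R$ to within a constant factor in time $2^{O(R^8)}$ times a polynomial. Our guarantee is relative to the integral optimum, and we do not prove that the flow relaxation has constant integrality gap.
\end{abstract}

\section{Introduction}

A multiflow instance $(G,H,u,d)$ consists of an undirected \emph{supply graph} $G$ with edge capacities $u$, and a \emph{demand graph} $H$ on the same nodes with values $d$ on its edges. A \emph{multiflow} sends $d(s,t)$ units between the ends of every demand $(s,t)\in E(H)$. It is \emph{integral} if each of its paths carries an integer amount, and \emph{unsplittable} if each demand uses a single path. Its \emph{congestion} is the least $\alpha$ for which every edge $e$ carries at most $\alpha u(e)$. A fractional multiflow of minimum congestion can be found by linear programming. This paper concerns the integral and unsplittable versions.

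Randomized rounding, due to Raghavan and Thompson \cite{RT}, gives an $O(\log n/\log\log n)$-approximation for the integral problem. In general undirected graphs no constant factor is possible under a standard complexity assumption \cite{AZ,ACGKTZ}. In planar graphs, deciding whether congestion $1$ is achievable is NP-complete \cite{MP}, which rules out a factor below $2$.

Constant factors are known for several special planar instances. These include instances with all terminals on one face \cite{OS}, instances where $G+H$ is planar \cite{Sey}, and instances where $G$ is series-parallel or has bounded outerplanarity \cite{CSW}. Recently Chekuri, Naves, Poremba and Shepherd \cite{CNPS} showed that a strongly uncrossed fractional flow can be rounded with congestion $2$. They deduced a constant-factor approximation for \emph{pairwise-planar} instances, where any two demands can be drawn in faces of $G$ without crossing. They also observe that forbidding crossings can raise the congestion polynomially, so that method cannot reach all planar instances. We know of no published guarantee for arbitrary planar instances that improves on randomized rounding. The following possibility was already recorded by Chekuri, Shepherd and Weibel \cite{CSW}.

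\begin{question}\label{q:main}
Does congestion minimization have a constant-factor approximation when $G$ is planar and $H$ is arbitrary?
\end{question}

We show that it does. Write $\dmax$ for the largest demand value.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ and a polynomial time algorithm which, given $(G,H,u,d)$ with $G$ planar, does one of the following:
\begin{enumerate}[label=\roman*.]
\item it finds an unsplittable flow in which every edge $e$ carries at most $C(u(e)+\dmax)$, or
\item it correctly reports that no unsplittable flow respects the capacities $u$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:approx}
In planar graphs there are polynomial time constant-factor approximation algorithms for minimum congestion integer multiflow, and for minimum congestion unsplittable flow under the no-bottleneck assumption.\footnote{We only need that the optimal congestion $\alpha^*$ satisfies $\alpha^*u(e)\ge\dmax$ for all $e$. This is automatic when all capacities are equal. It also holds when $\dmax\le\min_e u(e)$ and, as in \cite{CNPS}, congestion is taken to be at least $1$.}
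\end{corollary}

The algorithm uses two lower bounds on the optimum. One is the fractional optimum. The other comes from the fact that contracting edges can only make routing easier. For a face $z$ and an integer $R$, take the ball of radius $R$ around $z$ in the planar dual, and contract every edge of $G$ that does not belong to this ball. We call the result the \emph{local instance} $G_{z,R}$. Two questions arise. In discussing them we assume unit capacities and $\dmax\le 1$, and we let $n$ be the number of edges.

\begin{question}\label{q:local}
Suppose an instance has a fractional routing, and each of its local instances of small radius has an unsplittable routing. Does the whole instance have an unsplittable routing of constant congestion?
\end{question}

It does, and the radius can be an arbitrarily small power of $\log n$. Below, $\kappa$ is an absolute constant.

\begin{theorem}\label{thm:local-global}
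For every $\epsilon>0$ there is a constant $C_\epsilon$ such that the following holds. Let $c\ge1$ and $R=\kappa\lceil(\log n)^\epsilon\rceil$. Suppose we are given a fractional routing of $G$ with congestion at most $c$ and, for every face $z$, an unsplittable routing of $G_{z,R}$ with congestion at most $c$. Then we can compute in polynomial time an unsplittable routing of $G$ with congestion at most $C_\epsilon c$.
\end{theorem}

A local instance has \emph{dual radius} at most $R$, meaning that some face is within dual distance $R$ of all the others. It can still be as large as $G$ itself, and it can have nodes of huge degree through which many paths pass. Its treewidth is $O(R)$, but this alone does not help, since edge-disjoint paths is NP-hard already in series-parallel graphs \cite{NVZ}.

\begin{question}\label{q:fpt}
Can instances of small dual radius be solved efficiently, to within a factor that does not depend on the radius?
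\end{question}

\begin{theorem}\label{thm:solver}
There is an algorithm which, given a plane instance of dual radius at most $R$, where $R\ge2$, either finds an unsplittable routing of congestion at most $61$ or correctly reports that none has congestion at most $2$. Its running time is $2^{O(R^8)}$ times a polynomial in the input size.
\end{theorem}

Theorem~\ref{thm:main} follows by combining these two results with $\epsilon=1/16$.

We point out what is not proved here. The algorithm may reject an instance because of a local obstruction that the flow relaxation does not see. Hence we do not show that this relaxation has constant integrality gap in planar graphs, which is closely tied to the Gap-Conjecture of \cite{CSW}. Theorem~\ref{thm:local-global} does show that any large gap must already appear in a local instance. The constant $C$ is very large, and we make no attempt to optimize it.

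\subsection{Organization of the Paper}

Section~\ref{sec:prelims} describes routings in terms of face potentials and states the known results that we use. Section~\ref{sec:gluing} shows how to glue local routings along a routing that is only good at a large scale. Section~\ref{sec:rounding} constructs the large-scale routing and proves Theorem~\ref{thm:local-global}. Section~\ref{sec:solver} proves Theorem~\ref{thm:solver}, and Section~\ref{sec:final} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:approx}.

\subsection{Related Work}

Besides the classes above, unsplittable flows with small capacity violation are known for fully-planar and series-parallel instances \cite{AKPS}, outerplanar graphs \cite{AS}, and stellar-planar instances \cite{PS}. In each case the structure of $G$ or $H$ is restricted. For arbitrary planar instances, constant factors with constant congestion are known in the \emph{maximization} setting \cite{CKS-planar,SS}, where one may discard demands. A recent preprint \cite{OpenAI} announces that planar metrics embed into $L_1$ with constant distortion. This bounds the gap between cuts and fractional flows. It does not produce integral flows, and we do not use it.

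Our proofs draw on several earlier ideas. Representing planar flows by face potentials goes back to Hassin \cite{Hassin}. Solving pieces of small radius by dynamic programming is in the spirit of Baker's technique \cite{Baker}. Our gluing procedure is modelled on Lipschitz extension arguments that use covers of bounded multiplicity \cite{LS,LN}. In our setting the values must stay integral, and the loss must not depend on the number of commodities. Lemma~\ref{lem:layers} moves terminals to a common face and then applies the Okamura--Seymour theorem, a strategy from \cite{CKS-planar,CKS-tw,CSW}. Dynamic programs for edge-disjoint paths over small edge cuts, which forget the names of pairs that a cut does not separate, appear for example in \cite{GO}. The additional step that we need is a rerouting argument for nodes of large degree (Lemma~\ref{lem:split}).

\section{Routings and Face Potentials}\label{sec:prelims}

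\subsection{Multiflow Preliminaries}

Until Section~\ref{sec:final}, an \emph{instance} is a connected plane multigraph $G=(V,E)$, possibly with loops, together with commodities $1,\dots,k$. Commodity $i$ has terminals $s_i,t_i$ and \emph{size} $d_i\in(0,1]$. We let $n\ge2$ be an upper bound on $|E|$, and logarithms are base $2$. For $v\in\RR^k$ we write
\[
\norm{v}=\sum_{i=1}^k d_i|v_i|.
\]

Orient the edges arbitrarily. A \emph{routing} is a map $x:E\to\RR^k$ whose $i$th coordinate $x_i$ is a signed flow of value $1$ from $s_i$ to $t_i$. The \emph{load} of $x$ on $e$ is $\norm{x(e)}$, and the \emph{load of $x$} is the maximum of this over all edges. The routing is \emph{integral} if its values lie in $\ZZ^k$. By flow decomposition, a routing yields a fractional multiflow, and an integral routing yields an unsplittable flow, with no larger load on any edge. So it suffices to construct integral routings.

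\subsection{Potentials and Local Instances}

The nodes of the dual graph $G^*$ are the faces of $G$, and we identify its edges with $E$. Distances between faces are measured in $G^*$ with unit lengths. A \emph{potential} $p$ assigns a vector of $\RR^k$ to each face. It defines
\[
\partial p(e)=p(\text{face left of }e)-p(\text{face right of }e).
\]
We use the standard fact that the circulations in $G$ are exactly the maps $\partial p$. Thus if $x$ is a routing then so is $x-\partial p$, and any two routings differ by some $\partial p$. One may require $p$ to vanish on a chosen face, and then $p$ is integral whenever both routings are.

For a walk $W$ in $G^*$, let $x(W)$ be the sum of $\pm x(e)$ over the steps of $W$, with a plus sign when $W$ crosses $e$ from right to left. If $W$ goes from $f$ to $f'$, then $\partial p(W)=p(f')-p(f)$. Hence
\begin{equation}\label{eq:closed}
x(W)=y(W)\quad\text{for any two routings $x,y$ and any closed walk $W$.}
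\end{equation}

\begin{definition}[Local Instance]
Let $B(z,R)$ be the subgraph of $G^*$ induced by the faces at distance at most $R$ from $z$. The instance $G_{z,R}$ is obtained from $G$ by contracting the edges outside $B(z,R)$, discarding those among them that become loops. It keeps all the commodities.
\end{definition}

By planar duality, $G_{z,R}$ is a connected plane graph whose dual is $B(z,R)$. In particular its dual radius is at most $R$. Every routing of $G$ restricts to a routing of $G_{z,R}$.

\subsection{Known Tools}

We use four known results.

\begin{theorem}[Raghavan and Thompson \cite{RT}; Raghavan \cite{Rag}]\label{thm:RT}
A routing of load at most $c$ can be converted in polynomial time into an integral routing of load $O(c+\log n)$.
\end{theorem}

The next statement follows by applying the Okamura--Seymour theorem after doubling all capacities and demands, which makes the instance Eulerian.

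\begin{theorem}[Okamura and Seymour \cite{OS}]\label{thm:OS}
Suppose all sizes are $1$ and all terminals lie on one face. If $u$ is integral and some routing has load at most $u(e)$ on each edge $e$, then an integral routing with load at most $2u(e)$ on each edge $e$ can be found in polynomial time.
\end{theorem}

The last two results are decompositions of planar graphs, which we apply to $G^*$. The first is a consequence of the Klein--Plotkin--Rao decomposition.

\begin{theorem}[\cite{KPR,KLMN}; see also \cite{Filtser}]\label{thm:cover}
There are integers $K,\kappa\ge2$ such that, for any planar graph and integer $r\ge1$, one can compute in polynomial time $K$ partitions of the nodes with the following properties. Two nodes in a common part are at distance at most $\kappa r$. Every ball of radius $2r$ is contained in a part of at least one of the partitions.
\end{theorem}

The second is the \emph{shortcut partition} of Chang, Conroy, Le, Milenkovi\'c, Solomon and Than. We state the special case that we need.

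\begin{theorem}[{\cite[Theorem 1.2]{CCLMST}}]\label{thm:shortcut}
There is a constant $\eta$ such that, for any connected planar graph and integer $R\ge1$, one can compute in polynomial time a partition of the nodes into clusters with the following properties. Each cluster induces a connected subgraph of diameter at most $R$. If two nodes are at distance at most $R$, then their clusters are at distance at most $\eta$ in the graph obtained by contracting every cluster.
\end{theorem}

\section{Gluing Local Routings}\label{sec:gluing}

Routings of different local instances need not agree where they overlap. We reconcile them using a global integral routing as a guide. The guide may overload individual edges badly. We only ask that it behaves well on the scale of a ball.

\begin{definition}[Coarse Load]
A routing $y$ has \emph{coarse load at most $L$ at scale $R$} if $\norm{y(W)}\le LR$ for every walk $W$ in $G^*$ with at most $R$ edges.
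\end{definition}

On a ball, the guide differs from the local routing by an integral potential of norm $O(LR)$. We subtract this potential near the centre of the ball, and phase it out towards the boundary. Multiplying by a cutoff function would destroy integrality. Instead we remove the coordinates one at a time.

\subsection{Truncating Integer Vectors}

\begin{lemma}\label{lem:trunc}
There is an efficiently computable map $\rho:\ZZ^k\times\RR_{\ge0}\to\ZZ^k$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\rho(v,0)=v$, and $\rho(v,\tau)=0$ whenever $\tau\ge\norm v$;
\item $\norm{v-\rho(v,\tau)}\le\norm v$;
\item $\norm{\rho(v,\tau)-\rho(v',\tau')}\le\norm{v-v'}+|\tau-\tau'|+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\in\RR^k$ put $S_0=0$ and $S_i=\sum_{j\le i}d_j|v_j|$. Define $\bar\rho=\bar\rho(v,\tau)$ to have the same signs as $v$, and
\[
d_i|\bar\rho_i|=(S_i-\tau)_+-(S_{i-1}-\tau)_+ .
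\]
In words, we spend a budget $\tau$ on shrinking the coordinates of $v$ to zero, in order. Note that $\norm{\bar\rho}=(\norm v-\tau)_+$.

Increasing $\tau$ by $\delta$ does not increase any $|\bar\rho_i|$, and it lowers $\norm{\bar\rho}$ by at most $\delta$. So it moves $\bar\rho$ by at most $\delta$. Next, increase one quantity $d_j|v_j|$ by $\delta$ without reversing the sign of $v_j$. This does not decrease any $|\bar\rho_i|$; for $i>j$ we use the convexity of $S\mapsto(S-\tau)_+$. It raises $\norm{\bar\rho}$ by at most $\delta$, so again $\bar\rho$ moves by at most $\delta$. We can pass from $v$ to $v'$ by such steps and their reverses, with total size $\norm{v-v'}$. Hence $\bar\rho$ satisfies (c) without the term $2$.

If $v$ is integral, then $\bar\rho$ has at most one non-integral coordinate. Let $\rho$ be obtained by rounding that coordinate towards zero. Since sizes are at most $1$, we have $\norm{\rho-\bar\rho}\le1$, which gives (c). Properties (a) and (b) are immediate.
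\end{proof}

\subsection{The Gluing Lemma}

\begin{lemma}\label{lem:glue}
Let $r\ge1$ be an integer, $R=\kappa r$, and $L\ge1$. Suppose we are given an integral routing $y$ of $G$ with coarse load at most $L$ at scale $R$ and, for every face $z$, an integral routing $x^z$ of $G_{z,R}$ with load at most $L$. Then we can compute in polynomial time an integral routing of $G$ with load $O(L)$.
\end{lemma}

\begin{proof}
Let $\mathcal U_0,\dots,\mathcal U_{K-1}$ be the partitions of the faces given by Theorem~\ref{thm:cover}. We build integral routings $y_0=y,y_1,\dots,y_K$, using one partition in each round. Put $M_a=2\cdot3^aLR$. We maintain that
\begin{equation}\label{eq:inv}
\norm{y_a(W)}+LR\le M_a\quad\text{for every dual walk $W$ with at most $R$ edges.}
\end{equation}
This holds for $a=0$ by assumption.

Consider round $a$ and a part $U\in\mathcal U_a$. Choose $z\in U$, so that $U$ is contained in $B(z,R)$. Both $x^z$ and the restriction of $y_a$ are integral routings of $G_{z,R}$. Hence there is an integral potential $p_U$ on $B(z,R)$ with
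\[
y_a-x^z=\partial p_U \ \text{ on the edges of } B(z,R),\qquad p_U(z)=0 .
\]
For $f\in U$, let $W$ be a shortest walk from $z$ to $f$. It stays in $B(z,R)$, so \eqref{eq:inv} gives
\[
\norm{p_U(f)}\le\norm{y_a(W)}+\norm{x^z(W)}\le M_a .
\]
Let $\dist(f,\overline U)$ be the distance from $f$ to the faces outside $U$, which is infinite if there are none. For $f\in U$ define
\[
\tau(f)=\frac{M_a}{r}\min\{r,\ \dist(f,\overline U)-1\},\qquad
g(f)=p_U(f)-\rho\bigl(p_U(f),\tau(f)\bigr).
\]
Doing this for every part defines an integral potential $g$ on all faces. We set $y_{a+1}=y_a-\partial g$. By Lemma~\ref{lem:trunc}(b), $\norm{g(f)}\le M_a$ everywhere. So the left side of \eqref{eq:inv} grows by at most $2M_a$, and the invariant is preserved.

Now let $e$ be an edge with left face $f$ and right face $f'$. If $f$ and $f'$ lie in different parts, then $\tau(f)=\tau(f')=0$. So $g$ vanishes at both faces, and $y_{a+1}(e)=y_a(e)$. If they lie in the same part $U$, then
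\begin{equation}\label{eq:new}
y_{a+1}(e)=x^z(e)+\rho\bigl(p_U(f),\tau(f)\bigr)-\rho\bigl(p_U(f'),\tau(f')\bigr).
\end{equation}
Here $|\tau(f)-\tau(f')|\le M_a/r$ and $\norm{p_U(f)-p_U(f')}\le\norm{y_a(e)}+L$. By Lemma~\ref{lem:trunc}(c), in both cases
\begin{equation}\label{eq:growth}
\norm{y_{a+1}(e)}\le\norm{y_a(e)}+2L+M_a/r+2 .
\end{equation}

Finally, there is a round $a$ in which the ball of radius $2r$ around $f$ lies inside one part $U$. In that round both $f$ and $f'$ have distance at least $2r\ge r+1$ from $\overline U$, so $\tau(f)=\tau(f')=M_a$. Both truncations in \eqref{eq:new} then vanish. Thus $y_{a+1}(e)=x^z(e)$ has norm at most $L$, however large $y_a(e)$ was. Applying \eqref{eq:growth} to the remaining rounds gives
\[
\norm{y_K(e)}\le L+K\bigl(2L+2\cdot3^K\kappa L+2\bigr)=O(L). \qedhere
\]
\end{proof}

\section{Rounding at Large Scales}\label{sec:rounding}

In this section we construct the guide required by Lemma~\ref{lem:glue}. We first show that finding a guide at scale $R$ reduces to rounding a routing whose load is about $R$ times larger. Theorem~\ref{thm:RT} then provides a guide at scale $\log n$. This is too coarse for Theorem~\ref{thm:solver}, so we go on to lower the scale by repeatedly taking square roots.

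\subsection{From Large Loads to Coarse Loads}

\begin{lemma}\label{lem:coarse}
Let $x$ be a routing of $G$ with load at most $c$, and let $R\ge1$ be an integer. In polynomial time we can find a connected spanning subgraph $G'$ and a routing of $G'$ with load at most $3cR$, such that the following holds for all $A\ge1$. Any integral routing of $G'$ with load at most $3AcR$, extended by zero to $G$, has coarse load $O(Ac)$ at scale $R$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:shortcut} to $G^*$, and choose a rooted spanning tree of depth at most $R$ in each cluster. Let $S$ be the set of edges in these trees. Since $S$ is a forest in the dual, $G'=G-S$ is connected.

For a face $f$, let $p(f)=x(W_f)$, where $W_f$ is the tree path to $f$ from the root of its cluster. Then $\norm{p(f)}\le cR$, and $\partial p=x$ on $S$. So $x-\partial p$ is a routing of $G'$ with load at most $c+2cR\le3cR$.

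Let $y$ be an integral routing of $G'$ with load at most $3AcR$, and let $W$ be a dual walk with at most $R$ edges. The ends of $W$ are joined by a walk $W'$ consisting of at most $\eta$ edges between clusters and at most $\eta+1$ paths in the trees. Hence $W'$ has at most $(3\eta+2)R$ edges. Since $y$ vanishes on $S$, we have $\norm{y(W')}\le3\eta AcR$. Applying \eqref{eq:closed} to $W$ followed by the reverse of $W'$ gives $y(W)=y(W')+x(W)-x(W')$. Therefore
\[
\norm{y(W)}\le3\eta AcR+cR+(3\eta+2)cR=O(AcR). \qedhere
\]
\end{proof}

\subsection{Rounding in Graphs of Small Dual Radius}

The next lemma loses an additive term that is linear in the radius. It gives a constant factor whenever the load is at least as large as the radius.

\begin{lemma}\label{lem:layers}
Let $G$ have dual radius at most $R$, and let $x$ be a routing. In polynomial time we can find an integral routing whose load on each edge $e$ is at most $20\norm{x(e)}+10(R+1)\dmax$.
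\end{lemma}

\begin{proof}
First suppose that all sizes are $1$. Fix a breadth-first search tree of $G^*$ with depth at most $R$. For $0\le j\le R$, let $V_j$ be the set of nodes of $G$ incident with a face of depth at most $j$, and put $V_{-1}=\emptyset$. Note that $V_R=V$.

Let $G_j$ be obtained from $G$ by deleting the edges of the search tree that lead to faces of depths $1,\dots,j$. This merges all faces of depth at most $j$. So $G_j$ is connected, and $V_j$ lies on a single face of $G_j$. Each deleted edge has both ends in $V_{j-1}$. Therefore $G_j$ contains every edge with an end outside $V_{j-1}$.

Decompose each $x_i$ into $s_it_i$-paths, discarding cycles. The \emph{level} of commodity $i$ is the least $j$ such that the paths meeting $V_j$ carry at least half of its flow. By minimality, the paths avoiding $V_{j-1}$ also carry at least half. Let $\lambda_j(e)$ be the load that the commodities of level $j$ place on $e$, and let $u_j(e)=\lceil2\lambda_j(e)\rceil$.

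We route each level $j$ separately. For each of its commodities, take the paths that meet $V_j$ and scale them to total value $1$. Keep the initial segment of each path up to its first node in $V_j$, and the final segment from its last node in $V_j$. This sends one unit from every terminal of level $j$ to the set $V_j$, with load at most $2\lambda_j$. It is a single-commodity flow, so there is an integral one within the capacities $u_j$. We obtain a path from each $s_i$ to some $s_i'\in V_j$, and from each $t_i$ to some $t_i'\in V_j$. We stop these paths at their first node in $V_j$, so that they lie in $G_j$.

The new pairs $(s_i',t_i')$ can be routed fractionally in $G_j$ with load at most $2u_j$. Indeed, go back from $s_i'$ to $s_i$, follow the paths of $x_i$ that avoid $V_{j-1}$ (scaled by at most $2$), and continue from $t_i$ to $t_i'$. These pairs lie on one face of $G_j$, so Theorem~\ref{thm:OS} routes them integrally with load at most $4u_j$. In total, level $j$ is routed integrally with load at most $5u_j\le10\lambda_j+5$. Summing over the levels gives $10\norm{x(e)}+5(R+1)$.

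For general sizes, round each size up to the nearest number of the form $2^{-t}\dmax$ with $t\ge0$ an integer. This at most doubles the load of $x$. Apply the above to each size class, and multiply by its size. The distinct sizes sum to at most $2\dmax$, and the bound follows.
\end{proof}

\subsection{Lowering the Scale}

\begin{proposition}\label{prop:large}
For every integer $m\ge0$ there is a constant $A_m\ge1$ such that the following holds. If $c\ge(\log n)^{2^{-m}}$, then any routing of load at most $c$ can be converted in polynomial time into an integral routing of load at most $A_mc$.
\end{proposition}

\begin{proof}
We use induction on $m$. The case $m=0$ is Theorem~\ref{thm:RT}. Let $m\ge1$, let $x$ be a routing of load at most $c$, and put $R=\kappa\lceil c\rceil$. Since $c\ge1$, we have $c\le R\le2\kappa c$.

Lemma~\ref{lem:coarse} gives a subgraph $G'$ with a routing of load at most $3cR$. We have
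\[
3cR\ge c^2\ge(\log n)^{2^{-(m-1)}} .
\]
So by induction $G'$ has an integral routing of load at most $3A_{m-1}cR$. As a routing of $G$, it has coarse load $O(A_{m-1}c)$ at scale $R$.

For each face $z$, restrict $x$ to $G_{z,R}$ and apply Lemma~\ref{lem:layers}. This gives an integral routing of $G_{z,R}$ with load at most $20c+10(R+1)=O(c)$. Lemma~\ref{lem:glue} now yields an integral routing of $G$ with load $O(A_{m-1}c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local-global}]
Choose $m$ with $2^{-m}\le\epsilon$, and apply Lemma~\ref{lem:coarse} to the given fractional routing. Since $3cR\ge(\log n)^{\epsilon}$, Proposition~\ref{prop:large} gives an integral routing of $G'$ with load at most $3A_mcR$. It has coarse load $O(A_mc)$ at scale $R$. Lemma~\ref{lem:glue} combines it with the given local routings into an integral routing of load $O(A_mc)$.
\end{proof}

\section{Solving the Local Instances}\label{sec:solver}

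In this section we prove Theorem~\ref{thm:solver}. Let $G$ have dual radius at most $R$, where $R\ge2$. We first solve the linear program, and reject if there is no routing of load at most $2$. Commodities with $s_i=t_i$ are ignored.

Commodities of size at most $1/R$ are routed by Lemma~\ref{lem:layers}, with load at most $40+10(R+1)/R\le55$. We set them aside and round the remaining sizes up to powers of two. There are now at most $\log R+1$ distinct sizes, all in $[1/R,1]$, and there is a routing of load at most $4$. It suffices to either find an integral routing of load at most $6$, or certify that none has load at most $4$.

The obstacle to dynamic programming is that arbitrarily many commodities may pass through one node, so a small node separator can separate many of them. We first modify the instance so that the number of relevant commodities at each separator is bounded in terms of $R$.

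\subsection{Splitting Far Commodities}

Take a breadth-first search tree of $G^*$ with depth at most $R$. The edges outside it form a spanning tree $T$ of $G$. Each fundamental cut of $T$ is a fundamental cycle of the search tree, and so has at most
\[
w=2R+1
\]
edges. In particular, any two nodes of $G$ are separated by a cut with at most $w$ edges.

Let $T_i$ be the $s_it_i$-path in $T$, and put $q=4wR$. Since sizes are at least $1/R$, we have two simple bounds.
\begin{enumerate}[label=(B\arabic*)]
\item\label{b1} Each edge of $T$ lies on at most $q$ of the paths $T_i$, and their total size is at most $4w$. This holds because these commodities are separated by the fundamental cut of the edge, and there is a routing of load at most $4$.
\item\label{b2} In an unsplittable flow of load at most $4$, at most $q$ paths use edges of any one fundamental cut.
\end{enumerate}

Root $T$ arbitrarily. The \emph{apex} of commodity $i$ is the node of $T_i$ closest to the root. For a node $v$, the components of $T-v$ are the \emph{branches} at $v$. Let $\Gamma_v$ be the graph on these branches in which two branches are adjacent if an edge of $G$ joins them. Each branch is one side of a fundamental cut, so $\Gamma_v$ has maximum degree at most $w$.

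\begin{definition}[Far Commodity]
A commodity $i$ with apex $v$ is \emph{far} if $v\notin\{s_i,t_i\}$ and the branches containing $s_i$ and $t_i$ are at distance more than $q$ in $\Gamma_v$. The \emph{split instance} is obtained by replacing each far commodity $i$ by two commodities $(s_i,v)$ and $(v,t_i)$, both of size $d_i$.
\end{definition}

An integral routing of the split instance gives one of the original instance with no larger load. Splitting also preserves \ref{b1}. The point of the definition is that the converse holds up to an additive constant.

\begin{lemma}\label{lem:split}
If the instance has an integral routing of load at most $4$, then the split instance has an integral routing of load at most $6$.
\end{lemma}

\begin{proof}
Take an unsplittable flow of load at most $4$, with paths $P_i$. Call a far commodity \emph{bad} if $P_i$ avoids its apex. For each bad commodity $i$ we find a \emph{spur}: a path in $T$ that descends from the apex of $i$ to a node of $P_i$. We will make the spurs pairwise edge-disjoint. Each bad commodity can then visit its apex by going up its spur and back. This adds at most $2$ to the load of any edge, and proves the lemma.

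We process the nodes from the root downwards, keeping the spurs edge-disjoint. Consider a node $v$. A spur chosen earlier can enter the subtree of $v$ only through the edge from $v$ to its parent. So at most one does, and it enters at most one branch below $v$. Call the other branches below $v$ \emph{available}. All but at most two branches at $v$ are available.

Let $i$ be a bad commodity with apex $v$. The path $P_i$ induces a walk in $\Gamma_v$ between two branches at distance at least $q+1$. So it meets at least $q+2$ branches, of which at least $q$ are available. On the other hand, the ends of $P_i$ lie in different branches. So if $P_i$ meets a branch, then it uses an edge of the fundamental cut around that branch. By \ref{b2}, each branch is met by at most $q$ of these paths.

By Hall's theorem, we can assign distinct available branches to the bad commodities with apex $v$, so that each $P_i$ meets its assigned branch. The spur of $i$ descends from $v$ into this branch, to a node of $P_i$. These spurs are edge-disjoint from each other and from all earlier ones.
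\end{proof}

\subsection{Few Commodities Are Shared}

From now on we work with the split instance, and $k$, $d_i$ and $T_i$ refer to its commodities. For $F\subseteq E$, let $\bd(F)$ be the set of nodes incident with both an edge in $F$ and an edge outside $F$.

The graph $G$ is $(R+1)$-outerplanar, so its treewidth is $O(R)$ \cite{Bod}. Hence within our time bound we can compute a \emph{branch decomposition} of width $b=O(R)$ \cite{RS}. This is a rooted binary tree of edge sets. Its root is $E$, its leaves are single edges, each other set is the disjoint union of its two children, and every set $F$ in it has $|\bd(F)|\le b$.

Commodity $i$ is \emph{absent} from $F$ if $T_i$ has no edge in $F$. It is \emph{interior} to $F$ if all edges of $T_i$ are in $F$. Otherwise it is \emph{shared} by $F$.

\begin{lemma}\label{lem:shared}
If $|\bd(F)|\le b$, then $F$ shares at most $N=bq\bigl(1+b(w+1)^q\bigr)=2^{O(R^2\log R)}$ commodities.
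\end{lemma}

\begin{proof}
If $i$ is shared, then $T_i$ contains consecutive edges $va\in F$ and $va'\notin F$, and so $v\in\bd(F)$. We fix $v$ and count such commodities. If $v$ is not the apex of $i$, then $T_i$ uses the edge from $v$ to its parent. By \ref{b1} there are at most $q$ commodities of this kind.

Suppose that $v$ is the apex. The commodities created by splitting have their apex as a terminal, so $i$ is an original commodity that is not far. Therefore the branches of $a$ and $a'$ are joined by a path in $\Gamma_v$ with at most $q$ edges. Branches are connected, so $G-v$ contains an $aa'$-path $Q$ that stays in the branches on this path.

The cycle formed by $va$, $Q$ and $a'v$ begins with an edge in $F$ and ends with an edge outside $F$. So some node of $Q$ lies in $\bd(F)$. It follows that the branch of $a$ is within distance $q$ in $\Gamma_v$ of a branch containing a node of $\bd(F)$. There are at most $b(w+1)^q$ such branches. By \ref{b1}, the tree edge from $v$ into each of them lies on at most $q$ of the paths $T_i$.
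\end{proof}

\subsection{The Dynamic Program}

\begin{lemma}\label{lem:dp}
In time $2^{O(R^8)}$ times a polynomial, we can find an integral routing of the split instance with load at most $6$, or determine that there is none.
\end{lemma}

\begin{proof}
Let $y$ be the routing that sends each commodity along $T_i$. By \ref{b1} its load is at most $4w$. We seek $\phi:E\to\ZZ^k$, a circulation in every coordinate, such that
\begin{equation}\label{eq:cap}
\norm{y(e)+\phi(e)}\le6
\end{equation}
for all $e$. Note that \eqref{eq:cap} implies $\sum_i|\phi_i(e)|\le R(4w+6)$.

Let $F$ be a set in the branch decomposition. A \emph{partial solution} on $F$ is a map $\phi:F\to\ZZ^k$ that satisfies \eqref{eq:cap} on $F$ and conserves flow at every node outside $\bd(F)$. Its \emph{excess} is the matrix whose $(i,v)$ entry is the net outflow of $\phi_i$ at $v$. The excess is supported on the columns $\bd(F)$. Call a matrix \emph{elementary} if its only nonzero entries are a $1$ and a $-1$ in the same row.

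\begin{claim}\label{cl:small}
Every excess is a sum of at most $M=b^2wR(4w+6)=O(R^5)$ elementary matrices supported on $\bd(F)$.
\end{claim}
\begin{proof}
Decompose each $\phi_i$ into unit paths between nodes of $\bd(F)$, and cycles. Any two nodes are separated by at most $w$ edges. Over all commodities, each edge carries at most $R(4w+6)$ of the paths. So at most $wR(4w+6)$ paths join any given pair of nodes.
\end{proof}

Two commodities are \emph{twins for $F$} if they have the same size, and are either both absent from $F$ or both interior to $F$. The \emph{signature for $F$} of a matrix supported on $\bd(F)$ is its orbit under permutations of twin rows. A signature is \emph{realizable} if it contains the excess of a partial solution on $F$.

\begin{claim}\label{cl:merge}
Let $F$ have children $F_1,F_2$. A signature for $F$ is realizable if and only if it contains a matrix $\xi_1+\xi_2$, where for $j=1,2$ the matrix $\xi_j$ has a realizable signature for $F_j$.
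\end{claim}
\begin{proof}
A partial solution on $F$ restricts to partial solutions on $F_1$ and $F_2$, whose excesses add up to its own. This proves one direction.

For the other direction, observe that permuting absent twins maps partial solutions to partial solutions, because $y$ vanishes in those coordinates on the set in question. So for $j=1,2$ there is a partial solution $\phi^j$ on $F_j$ with excess $\pi_j\xi_j$, where $\pi_j$ only permutes twins that are interior to $F_j$.

The commodities interior to $F_1$ are absent from $F_2$, and vice versa. Hence $\pi_1$ and $\pi_2$ commute, $\pi_2\phi^1$ is a partial solution on $F_1$, and $\pi_1\phi^2$ is a partial solution on $F_2$. Together they have excess $\pi_1\pi_2(\xi_1+\xi_2)$. This matrix is supported on $\bd(F)$, so they form a partial solution on $F$. Finally, $\pi_1\pi_2$ only permutes twins for $F$, so the signature is that of $\xi_1+\xi_2$.
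\end{proof}

Working up from the leaves, we list the realizable signatures of each set, and store one partial solution for each. Consider a set $F$ with children $F_1,F_2$. By Claims~\ref{cl:small} and~\ref{cl:merge}, it suffices to examine the pairs $(\xi_1,\xi_2)$ in which each matrix is a sum of at most $M$ elementary matrices. Such a pair involves at most $2M$ rows.

Group the commodities shared by neither child according to their size, and according to whether they are interior to $F_1$, interior to $F_2$, or absent from both. There are at most $3(\log R+1)$ groups. Permuting rows within the groups changes none of the signatures for $F_1$, $F_2$ and $F$. So we may use only the shared commodities and $2M$ fixed representatives of each group, or all its members if it has fewer. By Lemma~\ref{lem:shared}, the number of pairs to examine is at most
\[
\Bigl(1+b^2\bigl(2N+6M(\log R+1)\bigr)\Bigr)^{2M}=2^{O(R^7\log R)} .
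\]
For each pair we look up the two signatures and check that the sum is supported on $\bd(F)$. The proof of Claim~\ref{cl:merge} then constructs a partial solution on $F$ from the stored ones.

At a leaf $F=\{e\}$, all but at most $q$ commodities are absent. So we can enumerate the vectors $\phi(e)$ directly, up to permutations of absent twins. At the root, $\bd(E)=\emptyset$, and the partial solutions are exactly the circulations that we seek.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
If the input has an integral routing of load at most $2$, then its large commodities, with rounded sizes, have one of load at most $4$. By Lemma~\ref{lem:split} the split instance has one of load at most $6$. So we may reject if Lemma~\ref{lem:dp} finds none. Otherwise we combine its output with the routing of the small commodities, for a total load of at most $6+55=61$.
\end{proof}

\section{The Approximation Algorithm}\label{sec:final}

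\begin{proof}[Proof of Theorem~\ref{thm:main}]
Scale so that $\dmax=1$, and let $k=|E(H)|$. Replace each edge $e$ by $\min\{k,\lceil u(e)\rceil\}$ parallel copies. Suppose that an unsplittable flow respects $u$. For each edge, assign the paths using it one at a time to a least loaded copy. That copy has load at most $1$ before each assignment, so we obtain an integral routing of load at most $2$ in the new graph.

We may therefore reject if the new graph has no routing of load at most $2$. Otherwise we treat its components separately. Fix a plane embedding of a component $G$ with at most $n$ edges, and let $R=\kappa\lceil(\log n)^{1/16}\rceil$.

Run the algorithm of Theorem~\ref{thm:solver} on $G_{z,R}$ for every face $z$. This takes polynomial time, since $2^{O(R^8)}=2^{O(\sqrt{\log n})}$. An integral routing of $G$ restricts to every local instance, so we may reject if any run does. If none rejects, Theorem~\ref{thm:local-global} with $\epsilon=1/16$ and $c=61$ gives an unsplittable flow with load at most $C=61C_{1/16}$ on each copy. Each original edge $e$ then carries at most $C\lceil u(e)\rceil\le C(u(e)+1)$.
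\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Let $\alpha^*$ be the optimal congestion. For each problem we describe a test that accepts every $\alpha\ge\alpha^*$. We run it on the polynomially many relevant powers of two, and keep the smallest accepted $\alpha$, which satisfies $\alpha\le2\alpha^*$.

For unsplittable flow, the test is Theorem~\ref{thm:main} with capacities $\alpha u$. Under the no-bottleneck assumption, each edge $e$ then carries at most $C(\alpha u(e)+\dmax)\le3C\alpha^*u(e)$.

For integer multiflow, let $u'=\lfloor\alpha u\rfloor$ and delete the edges with $u'(e)=0$. Find a fractional multiflow within $u'$, rejecting if there is none, and decompose each commodity into at most $|E(G)|$ paths. Route the integer part of the flow on each path. What remains of each demand is an integer no larger than $|E(G)|$, and we treat it as that many unit commodities.

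These commodities are part of the original demand. So if $\alpha\ge\alpha^*$, they can be routed integrally within $u'$. We apply Theorem~\ref{thm:main} to them, and reject if it does. Otherwise each edge carries at most $u'(e)+C(u'(e)+1)\le(2C+1)\alpha u(e)$ in total.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKPS} D. Alem\'an Espinosa, N. Kumar, J. Poremba and F. B. Shepherd. Unsplittable flow cut gap in undirected graphs. In \emph{Proc. SODA}, 1570--1605, 2026.

\bibitem{AS} D. Alem\'an Espinosa and N. Schlomberg. Pinning on tight cuts: improved algorithm and bounds for unsplittable multicommodity flows in outerplanar graphs. arXiv:2606.04456, 2026.

\bibitem{ACGKTZ} M. Andrews, J. Chuzhoy, V. Guruswami, S. Khanna, K. Talwar and L. Zhang. Inapproximability of edge-disjoint paths and low congestion routing on undirected graphs. \emph{Combinatorica} 30, 2010.

\bibitem{AZ} M. Andrews and L. Zhang. Hardness of the undirected congestion minimization problem. In \emph{Proc. STOC}, 2005.

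\bibitem{Baker} B. S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{J. ACM} 41, 1994.

\bibitem{Bod} H. L. Bodlaender. A partial $k$-arboretum of graphs with bounded treewidth. \emph{Theoret. Comput. Sci.} 209, 1998.

\bibitem{CCLMST} H.-C. Chang, J. Conroy, H. Le, L. Milenkovi\'c, S. Solomon and C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. In \emph{Proc. SODA}, 2024. arXiv:2308.00555.

\bibitem{CKS-planar} C. Chekuri, S. Khanna and F. B. Shepherd. Edge-disjoint paths in planar graphs with constant congestion. \emph{SIAM J. Comput.} 39, 2009.

\bibitem{CKS-tw} C. Chekuri, S. Khanna and F. B. Shepherd. A note on multiflows and treewidth. \emph{Algorithmica} 54, 2009.

\bibitem{CNPS} C. Chekuri, G. Naves, J. Poremba and F. B. Shepherd. Uncrossed multiflows and applications to disjoint paths. arXiv:2511.00254, 2025.

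\bibitem{CSW} C. Chekuri, F. B. Shepherd and C. Weibel. Flow-cut gaps for integer and fractional multiflows. \emph{J. Combin. Theory Ser. B} 103, 248--273, 2013.

\bibitem{Filtser} A. Filtser. On sparse covers of minor free graphs, low dimensional metric embeddings, and other applications. arXiv:2401.14060, 2024.

\bibitem{GO} R. Ganian and S. Ordyniak. The power of cut-based parameters for computing edge-disjoint paths. \emph{Algorithmica} 83, 726--752, 2021.

\bibitem{Hassin} R. Hassin. Maximum flow in $(s,t)$ planar networks. \emph{Inform. Process. Lett.} 13, 1981.

\bibitem{KPR} P. Klein, S. A. Plotkin and S. Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{Proc. STOC}, 682--690, 1993.

\bibitem{KLMN} R. Krauthgamer, J. R. Lee, M. Mendel and A. Naor. Measured descent: a new embedding method for finite metrics. \emph{Geom. Funct. Anal.} 15, 2005.

\bibitem{LS} U. Lang and T. Schlichenmaier. Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions. \emph{Int. Math. Res. Not.}, 2005.

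\bibitem{LN} J. R. Lee and A. Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.} 160, 2005.

\bibitem{MP} M. Middendorf and F. Pfeiffer. On the complexity of the disjoint paths problem. \emph{Combinatorica} 13, 97--107, 1993.

\bibitem{NVZ} T. Nishizeki, J. Vygen and X. Zhou. The edge-disjoint paths problem is NP-complete for series-parallel graphs. \emph{Discrete Appl. Math.} 115, 2001.

\bibitem{OS} H. Okamura and P. D. Seymour. Multicommodity flows in planar graphs. \emph{J. Combin. Theory Ser. B} 31, 75--81, 1981.

\bibitem{OpenAI} OpenAI. Planar graph metrics embed into $L_1$ with constant distortion. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{PS} J. Poremba and F. B. Shepherd. A family of well-behaved multiflow instances. arXiv:2611.03858, 2026.

\bibitem{Rag} P. Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. \emph{J. Comput. System Sci.} 37, 130--143, 1988.

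\bibitem{RT} P. Raghavan and C. D. Thompson. Randomized rounding: a technique for provably good algorithms and algorithmic proofs. \emph{Combinatorica} 7, 1987.

\bibitem{RS} N. Robertson and P. D. Seymour. Graph minors XIII. The disjoint paths problem. \emph{J. Combin. Theory Ser. B} 63, 1995.

\bibitem{SS} L. S\'eguin-Charbonneau and F. B. Shepherd. Maximum edge-disjoint paths in planar graphs with congestion 2. In \emph{Proc. FOCS}, 2011.

\bibitem{Sey} P. D. Seymour. On odd cuts and plane multicommodity flows. \emph{Proc. London Math. Soc.} 42, 1981.

\end{thebibliography}

\end{document}
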